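\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathsf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}

\begin{document}

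\title[Convex sets and polytopes with no Riesz bases]{Convex sets and polytopes with no Riesz bases of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite union of convex bodies can have a Riesz basis of
exponentials only if it is a polytope equidecomposable to a cube by
translations. This determines which convex bodies in dimensions two and three,
and which rational polytopes in any dimension, have such a basis.
\end{abstract}

\maketitle

\section{Introduction}

The shape of a domain limits the kind of Fourier expansion that it can carry.
For orthogonal expansions on convex domains, these limits are completely
understood. Riesz bases are far more flexible, and the first domains without
them were found only recently. We show that two basic geometric consequences
of orthogonality already follow from the Riesz basis property.

A set $S\subset\R^d$ is \emph{spectral} if $L^2(S)$ has an orthogonal basis of
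exponentials $e_\lambda(x)=e^{2\pi i\ip{\lambda}{x}}$. Fuglede \cite{F74}
conjectured that the spectral sets are the translational tiles. Lev and
Matolcsi \cite{LM22} proved this for convex bodies, and in particular showed
that a spectral convex body is a polytope. The faces of a spectral polytope
also have to balance each other. This was proved for facets by Kolountzakis and
Papadimitrakis \cite{KP02}, and for faces of all dimensions by Lev and Liu
\cite{LL21}.

To state the balance condition, we fix some terms. A \emph{convex body} is a
compact convex set with nonempty interior. A \emph{polytope} in $\R^d$ is a
finite union of $d$-dimensional convex polytopes. It is \emph{rational} if these
can be chosen with rational vertices. For a convex polytope $C$, let $C_v$ be
the face on which $\ip{\cdot}{v}$ is largest. For an orthonormal sequence
$\mathbf v=(v_1,\ldots,v_k)$ with $1\le k\le d-1$, put
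\begin{equation}\label{eq:hadwiger}
 H_{\mathbf v}(C)=\sum_{\eps\in\{-1,1\}^k}\eps_1\cdots\eps_k\,
 \vol_{d-k}\bigl((\cdots(C_{\eps_1v_1})\cdots)_{\eps_kv_k}\bigr).
\end{equation}
These \emph{Hadwiger invariants} are additive under dissections, and so are
defined for all polytopes. By a theorem of Jessen and Thorup \cite{JT78} and of
Sah \cite{S79}, they all vanish exactly when the polytope is
\emph{equidecomposable to a cube by translations}: it can be cut into finitely
many polytopes whose translates form a dissection of a cube. The theorem of
\cite{LL21} says that spectral polytopes have this property.

For $0<|S|<\infty$, the system $\{e_\lambda\}_{\lambda\in\Lambda}$ is a
\emph{Riesz basis} of $L^2(S)$ if it is complete and there are
$0<A\le B<\infty$ such that
\begin{equation*}
 A\sum|c_\lambda|^2\le\Bigl\|\sum c_\lambda e_\lambda\Bigr\|_{L^2(S)}^2
 \le B\sum|c_\lambda|^2
\end{equation*}
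for all finite sums. Such bases exist on finite unions of axis-parallel boxes
\cite{KN16}. They exist on every bounded measurable \emph{lattice multi-tile},
that is, a set whose translates by some lattice cover almost every point the same
positive number of times \cite{GL14,K15}. Debernardi and Lev \cite{DL22}
constructed them on every \emph{zonotope}, that is, every centrally symmetric
convex polytope whose faces of all dimensions are centrally symmetric.

The first set with no such basis is due to Kozma, Nitzan and Olevskii
\cite{KNO23}. It lies in $\R$, and Lee \cite{Lee26} has extended their example
to a large class of unions of intervals. For $d\ge2$, Wan
\cite[Theorem~1.1]{W26} excluded finite unions of balls, separated unions of
balls and shells, and convex polytopes with a facet parallel to no other facet,
together with their products with sets of finite positive measure.
Independently, Ortega-Cerd\`a \cite{OC26} excluded triangles and bounded convex
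domains with $C^2$ boundary. He also gave a criterion which requires a measure
on the boundary that vanishes on every nontrivial translate of the boundary.

Neither Wan's theorem nor this criterion applies to a convex polytope whose
facets come in parallel pairs, such as the octahedron. The same is true of a
symmetric planar convex body bounded by a sequence of edges accumulating at two
points. This leaves the following question.

\begin{question}\label{ques}
Suppose that $L^2(S)$ has a Riesz basis of exponentials.
\begin{enumerate}
\item[(i)] If $S$ is a convex body, must it be a polytope?
\item[(ii)] If $S$ is a polytope, must its Hadwiger invariants vanish?
\end{enumerate}
\end{question}

Both answers are positive. Throughout, $K\subset\R^m$ is a measurable set with
$0<|K|<\infty$. We allow $m=0$, in which case $S\times K$ means $S$ and $|K|=1$.

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $S\subset\R^d$ be a finite union of convex bodies. Suppose
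that $L^2(S)$, or more generally $L^2(S\times K)$, has a Riesz basis of
exponentials. Then:
\begin{enumerate}
\item[(i)] $S$ is a polytope.
\item[(ii)] All Hadwiger invariants of $S$ vanish. Equivalently, $S$ is
equidecomposable to a cube by translations.
\end{enumerate}
\end{theorem}

The bodies may overlap, and no smoothness is assumed. Combined with the
existence results quoted above, the theorem gives exact characterizations.

\begin{corollary}\label{cor:main}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] A convex body in $\R^d$ with a Riesz basis of exponentials is a
centrally symmetric polytope with centrally symmetric facets.
\item[(ii)] A convex body in $\R^2$ or $\R^3$ has a Riesz basis of exponentials
if and only if it is a zonotope.
\item[(iii)] For a rational polytope in $\R^d$, convex or not, the following are
equivalent: it has a Riesz basis of exponentials; its Hadwiger invariants
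vanish; it is a lattice multi-tile.
\end{enumerate}
\end{corollary}

Thus the planar convex bodies with such a basis are the centrally symmetric
polygons, and the cube is the only Platonic solid with one.
Theorem~\ref{thm:main} contains parts (i), (ii) and (iv) of
\cite[Theorem~1.1]{W26}. The remaining parts concern shells and are contained in
Proposition~\ref{prop:shells}. Invertible affine images need no separate
treatment, because an affine change of variables preserves the existence of a
basis.

\begin{remark}
We do not prove the converse of Theorem~\ref{thm:main} for all irrational
polytopes. For convex bodies, the undecided cases have $d\ge4$. The regular
$120$-cell is one of them.
\end{remark}

Both parts of the proof start from the fact, used in \cite{KNO23,W26}, that a
basis for $S$ is a basis for every translate of $S$. Following \cite{W26}, we
view the translates as windows inside one larger set.

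For part (i) we use an idea of Ortega-Cerd\`a \cite{OC26}, developed on the line
by Lee \cite{Lee26}. One passes to a Hilbert space in which a single point has
positive mass, and there two limits of windows cannot be strictly nested. Our
contribution is to produce nested limits by taking \emph{iterated} limits in two
different ways. For the open unit disk $D$, consider
\begin{equation*}
 \lim_{t_2\downarrow0}\lim_{t_1\downarrow0}\one_D\bigl(y+(t_2,t_1)\bigr),
 \qquad
 \lim_{t_2\downarrow0}\lim_{t_1\downarrow0}\one_D\bigl(y+(t_1,t_1t_2)\bigr).
\end{equation*}
The first is the indicator of $D$ together with the open left semicircle. The
second contains one more point, namely $(0,-1)$. For a general convex body, the
first kind of limit sees inscribed simplices and the second sees supporting
half-spaces. They agree in all coordinate systems only for polytopes.

Part (ii) needs a different method, since we have to compare the sizes of faces.
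Suppose that we translate the facet hyperplanes orthogonal to $v$ by $hv$ and
keep the others fixed. The volume changes by $hH_v(S)+o(h)$. Near each facet,
however, the new set agrees with a translate of $S$, for which we have a basis.
We show that thin layers in independent directions interact very little, as
measured by a trace that extends volume. An index argument then shows that the
change of volume is $o(h)$. For faces of codimension $k$, we make $k$ such
motions on different scales and take a mixed difference.

Section~\ref{sec:main} proves the two analytic criteria.
Section~\ref{sec:geom} contains the geometry and the proofs of
Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.
Section~\ref{sec:holes} deals with sets that have holes.

\section{Main proof}\label{sec:main}

In this section $S\subset\R^d$ is a nonempty bounded open set with
$|\partial S|=0$, and $\{e_\lambda\}_{\lambda\in\Lambda}$ is a Riesz basis of
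$L^2(S\times K)$ with bounds $A,B$. Inner products are linear in the first
variable, projections are orthogonal, and ideals are closed and two-sided.

A translation multiplies each $e_\lambda$ by a unimodular constant. Hence we have
a Riesz basis with the same bounds on every $(S+t)\times K$. A bounded open set
$U\subset\R^d$ is covered by finitely many translates of $S$, so
\begin{equation*}
 T_U:\ell^2(\Lambda)\to L^2(U\times K),\qquad T_Uc=\sum c_\lambda e_\lambda,
\end{equation*}
is bounded. Fix an open axis-parallel cube $U\supset S+B(0,2)$, and put
\begin{equation*}
 \HH=L^2(U\times K),\qquad T=T_U,\qquad G=TT^*.
\end{equation*}
For $E\subset\R^d$, let $P_E$ be multiplication by $\one_{E\times K}$. Let $\Pi$
be the projection onto $\ran T$. The nonzero spectrum of $G$ lies in
$[A,\norm T^2]$, so $\Pi$ is a continuous function of $G$.

As in \cite[Lemma~2.2]{OC26}, the basis property becomes a distance estimate:
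\begin{equation}\label{eq:gap}
 \norm{P_{S+t}-\Pi}\le q:=\bigl(1-A/\norm T^2\bigr)^{1/2}<1
 \qquad(|t|\le1).
\end{equation}
Indeed, $P=P_{S+t}$ maps $\ran\Pi$ onto $\ran P$ and is bounded below there by
$\sqrt A/\norm T$. The adjoint map $\Pi:\ran P\to\ran\Pi$ therefore has the same
lower bound. So $(1-P)\Pi$ and $(1-\Pi)P$ have norm at most $q$. Now
$P-\Pi=(1-\Pi)P-\Pi(1-P)$, and these two terms act on orthogonal subspaces and
have orthogonal ranges.

\subsection{Limits of windows}

A \emph{chart} is a $C^1$ diffeomorphism $\gamma$ from a cube $(0,\eps)^d$ onto
an open subset of $B(0,1)$. For $E\subset\R^d$, define $E^\gamma$ by
\begin{equation}\label{eq:limit}
 \one_{E^\gamma}(y)=\lim_{t_d\downarrow0}\cdots\lim_{t_1\downarrow0}
 \one_E\bigl(y+\gamma(t)\bigr).
\end{equation}
We say that $E^\gamma$ exists if each successive limit exists for every $y$ and
for all values of the remaining variables. Null sets are not ignored here.

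\begin{theorem}\label{thm:nested}
If $S^\gamma$ and $S^{\gamma'}$ exist and $S^\gamma\subset S^{\gamma'}$, then
$S^\gamma=S^{\gamma'}$.
\end{theorem}

\begin{proof}
Suppose that $y_0\in S^{\gamma'}\setminus S^\gamma$. Then $y_0\in U$. Fix a free
ultrafilter on $\mathbb N$, and let $\widetilde\HH$ be the Hilbert space of
bounded sequences in $\HH$ modulo those tending to zero along the ultrafilter.
Each bounded operator $a$ on $\HH$ acts termwise on $\widetilde\HH$, and
$a\mapsto\widetilde a$ is an isometric $*$-homomorphism. Let
$f\in\widetilde\HH$ be represented by unit vectors $f_i$ supported in
$B(y_0,1/i)\times K$. If $M_\varphi$ is multiplication by
$\varphi\in C(\overline U)$, then $\widetilde M_\varphi f=\varphi(y_0)f$.

Let $\HH_0$ be the smallest closed subspace that contains $f$ and is invariant
under $\widetilde\Pi$ and all $\widetilde M_\varphi$. It is separable, and
$\Pi_0=\widetilde\Pi|_{\HH_0}$ is a projection. The spectral theorem gives a
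projection-valued Borel measure $\EE$, supported in $\overline U$, such that
$\widetilde M_\varphi=\int\varphi\dd\EE$ on $\HH_0$. We have $\EE(\{y_0\})f=f$.
Call a Borel set $W$ \emph{good} if $\norm{\EE(W)-\Pi_0}\le q$.

We first show that $S+t$ is good for almost every $t\in B(0,1)$. By
separability, some finite measure $\sigma$ has the same null sets as $\EE$.
Since
\begin{equation*}
 \int_{\R^d}\sigma(\partial S+t)\dd t=|\partial S|\,\sigma(\R^d)=0,
\end{equation*}
we have $\EE(\partial S+t)=0$ for almost every $t$. For such $t$, choose
continuous functions $0\le\varphi_i\le\one_{S+t}\le\psi_i\le1$, with
$\varphi_i\to\one_{S+t}$ and $\psi_i\to\one_{\overline S+t}$ pointwise. For
$g\in\HH_0$,
\begin{equation*}
 \norm{(\widetilde P_{S+t}-\widetilde M_{\varphi_i})g}
 \le\norm{\widetilde M_{\psi_i-\varphi_i}g}
 \longrightarrow\norm{\EE(\partial S+t)g}=0.
\end{equation*}
Thus $\widetilde P_{S+t}=\EE(S+t)$ on $\HH_0$, and \eqref{eq:gap} shows that
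$S+t$ is good.

If $\one_{W_i}\to\one_W$ pointwise, then $\EE(W_i)\to\EE(W)$ strongly. So a
pointwise limit of a sequence of good sets is good. As $\gamma$ is a
diffeomorphism, $S-\gamma(t)$ is good for almost every $t$. By Fubini's theorem,
for almost every $(t_2,\ldots,t_d)$ we can take the first limit in
\eqref{eq:limit} along a sequence of good sets. Repeating this with
$t_2,\ldots,t_d$ shows that $S^\gamma$ is good. So is $S^{\gamma'}$.

If $W$ is good, then $\Pi_0$ maps $\ran\EE(W)$ bijectively onto $\ran\Pi_0$.
Indeed, it is bounded below there by $1-q$, and $\Pi_0\EE(W)\Pi_0$ is invertible
on $\ran\Pi_0$. Two nested subspaces with this property are equal. But $f$
belongs to $\ran\EE(S^{\gamma'})$ and is orthogonal to $\ran\EE(S^\gamma)$, a
contradiction.
\end{proof}

\subsection{Moving the faces}\label{subsec:faces}

For the rest of this section, $S$ is the interior of a polytope. Choose finitely
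many hyperplanes so that $\overline S$ is a union of closed $d$-dimensional cells
$C$ of their arrangement. We write each cell as an intersection of closed
half-spaces, using one half-space for every hyperplane.

Fix an orthonormal sequence $\mathbf v=(v_1,\ldots,v_k)$ with $1\le k\le d-1$.
The \emph{class} of a unit vector $n$ is the least $j$ such that
$n\in\operatorname{span}\{v_1,\ldots,v_j\}$. If there is no such $j$, the class
is $k+1$. Vectors of distinct classes are linearly independent. The class of a
hyperplane or half-space is that of its normal.

Given $s\in\R^k$, translate every half-space of class $j\le k$ by $s_jv_j$, and
leave those of class $k+1$ fixed. The cells $C$ become sets $C(s)$ with disjoint
interiors. Their union $S(s)$ lies in $U$ when $s$ is small. For small $h>0$, put
\begin{equation}\label{eq:delta}
 h_j=h^{k+1-j},\qquad
 \Delta(h)=\sum_{\omega\in\{0,1\}^k}(-1)^{k-|\omega|}
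 \bigl|S(\omega_1h_1,\ldots,\omega_kh_k)\bigr|,
\end{equation}
where $|\omega|$ is the sum of the coordinates of $\omega$.

\begin{theorem}\label{thm:volume}
We have $\Delta(h)=o(h_1\cdots h_k)$ as $h\downarrow0$.
\end{theorem}

The proof uses four lemmas. The first expresses volume as a trace per unit
volume of frequencies, in the spirit of Landau's density theorem \cite{La67}. By
a trace we mean a bounded positive functional $\phi$ with $\phi(ab)=\phi(ba)$.
Let $Q_R=[-R,R]^{d+m}$. For a bounded operator $a$ on $\HH$, define
\begin{equation*}
 \tau(a)=\lim_R\frac1{|K||Q_R|}\int_{Q_R}\ip{ae_\xi}{e_\xi}\dd\xi,
 \qquad \norm a_\tau=\tau(a^*a)^{1/2},
\end{equation*}
where $R\in\mathbb N$ tends to infinity along a fixed free ultrafilter. This
functional is positive, and $\tau(P_E)=|E\cap U|$. Let $\mathcal M$ be the
$C^*$-algebra generated by $G$ and all the $P_E$.

\begin{lemma}\label{lem:trace}
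The functional $\tau$ is a trace on $\mathcal M$.
\end{lemma}

\begin{proof}
It suffices to prove $\tau(ab)=\tau(ba)$ for every bounded $a$, when $b=P_E$ or
$b=G$. Let $\mu$ be either Lebesgue measure on $\R^{d+m}$ or the counting measure
of $\Lambda$. In both cases
\begin{equation}\label{eq:bessel}
 \int|\ip f{e_\eta}|^2\dd\mu(\eta)\lesssim\norm f^2\qquad(f\in\HH).
\end{equation}
The product $\ip{e_\xi}{e_\eta}$ is a continuous function of $\xi-\eta$ and is
positive at zero. Taking $f=e_\xi$ therefore shows that $\mu$ is uniformly
bounded on unit cubes.

Let $g\in L^2(\R^{d+m})$ and
$\kappa(\xi,\eta)=g(\xi-\eta)\ip{ae_\eta}{e_\xi}$. Let $D_R$ be the set of pairs
$(\xi,\eta)$ with exactly one member in $Q_R$. By \eqref{eq:bessel}, the integral
of $|\ip{ae_\eta}{e_\xi}|^2$ over $D_R$ against $\mathrm d\xi\dd\mu(\eta)$ is
$O(|Q_R|)$. By dominated convergence,
\begin{equation*}
 \iint_{D_R}|g(\xi-\eta)|^2\dd\xi\dd\mu(\eta)
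 =\int|g(z)|^2\mu\bigl(Q_R\triangle(Q_R-z)\bigr)\dd z=o(|Q_R|).
\end{equation*}
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:swap}
 \iint_{\xi\in Q_R}\kappa\dd\xi\dd\mu(\eta)
 -\iint_{\eta\in Q_R}\kappa\dd\xi\dd\mu(\eta)=o(|Q_R|).
\end{equation}

For $b=P_E$, take Lebesgue measure and $g(\xi-\eta)=\ip{be_\xi}{e_\eta}$.
Plancherel's theorem gives $\int\kappa\dd\eta=\ip{abe_\xi}{e_\xi}$ and
$\int\kappa\dd\xi=\ip{bae_\eta}{e_\eta}$. So \eqref{eq:swap} is the required
identity.

For $b=G$, take the counting measure and $g(\xi-\eta)=\ip{e_\xi}{e_\eta}$. Then
$\int\kappa\dd\mu(\eta)=\ip{aGe_\xi}{e_\xi}$ and
$\int\kappa\dd\xi=\ip{ae_\eta}{e_\eta}$. Hence
\begin{equation*}
 \tau(aG)=\lim_R\frac1{|K||Q_R|}\sum_{\lambda\in\Lambda\cap Q_R}
 \ip{ae_\lambda}{e_\lambda}.
\end{equation*}
Applying this to $a^*$ gives $\tau(Ga)=\overline{\tau(a^*G)}=\tau(aG)$.
\end{proof}

Let $\mathcal N$ consist of the coordinate vectors and the unit normals of the
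chosen hyperplanes. A \emph{slab} with normal $n\in\mathcal N$ is a set
$\Sigma=\{y:\ip ny\in J\}$, where $J$ is an interval, possibly empty or
unbounded. Its \emph{width} is $|J|$. Slabs with independent normals meet $U$ in
a set whose volume is at most a constant times the product of their widths. The
next lemma shows that inserting copies of $G$ between the slabs costs only a
logarithmic factor. The proof uses a dyadic decomposition of
Rademacher--Menshov type.

\begin{lemma}\label{lem:slabs}
Let $w$ be a product of $L$ factors, each equal to $G$ or to $P_\Sigma$ for a
slab $\Sigma$. Suppose that $r$ of these slabs have linearly independent normals
and widths at most $\delta_1,\ldots,\delta_r$, where
$0<\delta:=\delta_1\cdots\delta_r\le1/2$. Then
\begin{equation*}
 \norm w_\tau\lesssim\delta^{1/2}\log^p(1/\delta).
\end{equation*}
The exponent $p$ and the implied constant may depend on $L$, but not on the
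intervals defining the slabs.
\end{lemma}

\begin{proof}
We first replace the average over frequencies by an average over translations.
Write $\xi=(\xi',\xi'')\in\R^d\times\R^m$. Let $f$ be the $L^2$-normalized
indicator of $[-\frac1{4R},\frac1{4R}]^d$, so that
$|\widehat f(\xi')|^2\gtrsim R^{-d}$ on $[-R,R]^d$. Fix $\xi''$, and put
$u(y,z)=f(y)e_{\xi''}(z)$ on $\R^d\times K$. Let $u_x\in\HH$ be the restriction
of $u(y-x,z)$ to $U\times K$. It vanishes unless $x\in U_1:=U+[-1,1]^d$. Since
$\int u_x\,e_{\xi'}(x)\dd x=\widehat f(\xi')e_\xi$, Plancherel's theorem for
$\HH$-valued functions gives
\begin{equation}\label{eq:plancherel}
 R^{-d}\int_{[-R,R]^d}\norm{we_\xi}^2\dd\xi'
 \lesssim\int_{U_1}\norm{wu_x}^2\dd x.
\end{equation}
It is enough to bound the right-hand side uniformly in $R$ and $\xi''$.

Put $U'=U-U_1$ and $G'=T_{U'}T_{U'}^*$. For $x\in U_1$, translation by $-x$
identifies $\HH$ with $L^2((U-x)\times K)\subset L^2(U'\times K)$. It sends $u_x$
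to $P_{U-x}u$ and $P_\Sigma$ to $P_{\Sigma-x}$. It sends
$G=\sum_\lambda\ip{\cdot}{e_\lambda}e_\lambda$ to $P_{U-x}G'P_{U-x}$, because the
unimodular factors cancel. Since $U$ is an intersection of $d$ slabs,
\begin{equation}\label{eq:word}
 \norm{wu_x}=\norm{P_{\Sigma_p-x}M_p\cdots P_{\Sigma_1-x}M_1u},
 \qquad M_i\in\{1,G'\}.
\end{equation}
Here $p$ is bounded in terms of $L$ and $d$, and the slabs
$\Sigma_i=\{y:\ip{n_i}y\in J_i\}$ include those of $w$. Only the part of each
slab inside $U$ matters. So we may assume that the $J_i$ are open subintervals of
one fixed bounded interval.

Decompose each $J_i-\ip{n_i}x$ into its maximal half-open dyadic subintervals.
The dyadic parent of such a subinterval contains an endpoint of
$J_i-\ip{n_i}x$. In particular, each length occurs at most twice. The lengths are
$2^{-j}$, with $j$ bounded below by a fixed constant.

Let $\mathbf I=(I_1,\ldots,I_p)$ be a tuple of dyadic intervals. We call
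$\mathbf j=(j_1,\ldots,j_p)$ its scale, where $|I_i|=2^{-j_i}$. Let
$u_{\mathbf I}$ be the vector on the right of \eqref{eq:word} with each
$\Sigma_i-x$ replaced by $\{y:\ip{n_i}y\in I_i\}$. It does not depend on $x$.
Summing over $I_p$, then over $I_{p-1}$, and so on, we obtain
\begin{equation}\label{eq:orth}
 \sum_{\mathbf I\text{ of scale }\mathbf j}\norm{u_{\mathbf I}}^2
 \le\norm u^2\prod_i\norm{M_i}^2\lesssim1.
\end{equation}
Let $X_{\mathbf I}$ be the set of $x\in U_1$ such that every $I_i$ occurs in the
decomposition of $J_i-\ip{n_i}x$. On this set, $\ip{n_i}x$ is confined to an
interval of length $|J_i|$. It is also confined to two intervals of length
$2|I_i|$. Using the first fact for the $r$ independent normals, and the second
for the shortest $I_i$, we get
\begin{equation}\label{eq:measure}
 |X_{\mathbf I}|\lesssim\min\{\delta,2^{-\max_ij_i}\}.
\end{equation}
Expanding \eqref{eq:word} gives
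\begin{equation*}
 \norm{wu_x}\le\sum_{\mathbf j}\ \sum_{\mathbf I\text{ of scale }\mathbf j}
 \one_{X_{\mathbf I}}(x)\norm{u_{\mathbf I}},
\end{equation*}
and the inner sum has at most $2^p$ nonzero terms. By Minkowski's inequality,
\eqref{eq:orth} and \eqref{eq:measure},
\begin{equation*}
 \Bigl(\int_{U_1}\norm{wu_x}^2\dd x\Bigr)^{1/2}
 \lesssim\sum_{j\ge0}(1+j)^{p-1}\min\{\delta,2^{-j}\}^{1/2}
 \lesssim\delta^{1/2}\log^p(1/\delta).
\end{equation*}
Together with \eqref{eq:plancherel}, this proves the lemma.
\end{proof}

Lemma~\ref{lem:slabs} applies to finite products, whereas $\Pi$ is only a norm
limit of polynomials in $G$. A fixed error in norm would normally overwhelm a
quantity of size $h_1\cdots h_k$. For a difference of two projections, such an
error does no harm. This rests on the identity for odd powers used by Avron,
Seiler and Simon \cite{ASS94}.

\begin{lemma}\label{lem:index}
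Let $\phi$ be a trace on a unital $C^*$-algebra. Let $D,e$ be projections with
$D-e=a+b$, where $\norm a\le1/4$. Then $|\phi(D-e)|\le16\,\phi(b^*b)$.
\end{lemma}

\begin{proof}
Put $x=D-e$ and $y=1-D-e$. Then $xy=-yx$ and $x^2+y^2=1$. For odd $l$,
\begin{equation*}
 \phi(x^ly^2)=\phi(yx^ly)=-\phi(x^ly^2),
\end{equation*}
so $\phi(x^{l+2})=\phi(x^l)$. By polynomial approximation,
$\phi(F(x))=F(1)\phi(x)$ for every odd $F\in C[-1,1]$. Let
$g(t)=\max\{2|t|-1,0\}$ and $F(t)=\operatorname{sgn}(t)g(t)^2$. Writing
$\norm c_\phi=\phi(c^*c)^{1/2}$, we obtain $|\phi(x)|\le\norm{g(x)}_\phi^2$.
Since $g$ vanishes on $[-\frac12,\frac12]$ and $0\le g\le1$ on $[-1,1]$,
\begin{equation*}
 \tfrac12\norm{g(x)}_\phi\le\norm{(a+b)g(x)}_\phi
 \le\tfrac14\norm{g(x)}_\phi+\norm b_\phi.
\end{equation*}
Hence $\norm{g(x)}_\phi\le4\norm b_\phi$.
\end{proof}

To use this lemma, we need to turn an alternating sum of projections into a
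single difference. We iterate the difference construction of operator $K$-theory
(compare \cite{KY06}). A trace is extended to matrices by summing over the
diagonal.

\begin{lemma}\label{lem:cube}
Let $\II_0,\ldots,\II_k$ be ideals in a unital $C^*$-algebra $\mathcal A$. For
$\nu=(\nu_0,\ldots,\nu_k)\in\{0,1\}^{k+1}$, let $R_\nu\in\mathcal A$ be
projections. Suppose that $R_\nu-R_{\nu'}\in\II_j$ whenever $\nu$ and $\nu'$
differ only in coordinate $j$. Then there are projections $D,e$ in a matrix
algebra over $\mathcal A$ such that all entries of $D-e$ lie in
$\II_0\cap\cdots\cap\II_k$, and
\begin{equation*}
 \phi(D-e)=\sum_\nu(-1)^{k+1-|\nu|}\phi(R_\nu)
\end{equation*}
for every trace $\phi$ on $\mathcal A$.
\end{lemma}

\begin{proof}
For projections $P,Q$ of the same size, put
\begin{equation*}
 Z=\begin{pmatrix}1-Q&Q\\Q&1-Q\end{pmatrix},\qquad
 D(P,Q)=Z\begin{pmatrix}P&0\\0&1-Q\end{pmatrix}Z.
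\end{equation*}
The matrix $Z$ is a self-adjoint unitary, so $D(P,Q)$ is a projection. With
$e=\diag(0,1)$, direct calculation gives
\begin{equation}\label{eq:difference}
 D(Q,Q)=e,\qquad\phi\bigl(D(P,Q)-e\bigr)=\phi(P)-\phi(Q).
\end{equation}
Replace each pair $R_{(1,\omega)},R_{(0,\omega)}$ by
$D(R_{(1,\omega)},R_{(0,\omega)})$. This removes coordinate $0$. Remove
coordinates $1,\ldots,k$ in the same way. Since $D(P,Q)$ is a polynomial in
$P,Q$, the congruences in the remaining coordinates are preserved at each step.

By induction and \eqref{eq:difference}, after coordinate $j$ has been removed,
all the projections are congruent to the current $e$ modulo each of
$\II_0,\ldots,\II_j$. Indeed, the two projections combined at that step are
congruent to each other modulo each of these ideals. At the end one projection
$D$ remains. The trace formula follows by iterating the second identity in
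\eqref{eq:difference}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Fix a small $h_0>0$. The bounded families $(a_h)_{0<h<h_0}$ in $\mathcal M$ form
a $C^*$-algebra under the supremum norm. Let $\mathcal A$ be the unital
$C^*$-subalgebra generated by the constant family $G$ and all families
$(P_{\Sigma_h})$, where the slabs $\Sigma_h$ have a normal $n$ independent of
$h$. It contains the constant family $\Pi$. For each $h$, the functional
$a\mapsto\tau(a_h)$ is a trace on $\mathcal A$.

For $1\le j\le k$, say that a slab family has \emph{type} $(i,j)$ if its normal
has class $i$ and its width is $O(h_j)$. Let $\II_j$ be the ideal generated by
the families of type $(j,j)$. Let $\II_0$ be the ideal generated by the families
of all types $(i,j)$ with $i>j$.

We claim that every element of $\II_0\cap\cdots\cap\II_k$ is a norm limit of
elements $b$ with
\begin{equation}\label{eq:negligible}
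 \norm{b_h}_\tau^2=o(h_1\cdots h_k).
\end{equation}
In a $C^*$-algebra, the intersection of finitely many ideals is the closed span
of their product. So it suffices to check \eqref{eq:negligible} for a finite
product $b$ of generators that has factors of types $(1,1),\ldots,(k,k)$, and one
more factor of a type $(i,j)$ with $i>j$. If $i=k+1$, these $k+1$ slabs have
independent normals, and $h_j\le h$. If $i\le k$, we omit the slab of type
$(i,i)$. The other $k$ slabs have independent normals, and $h_j\le hh_i$. In
both cases Lemma~\ref{lem:slabs} applies with $\delta$ a constant multiple of
$h\cdot h_1\cdots h_k$. This proves the claim.

For $\omega\in\{0,1\}^k$, let $t_\omega=\sum_j\omega_jh_jv_j$, and consider the
families
\begin{equation*}
 P_\omega=\bigl(P_{S(\omega_1h_1,\ldots,\omega_kh_k)}\bigr)_h,
 \qquad P'_\omega=(P_{S+t_\omega})_h.
\end{equation*}
All of them are given by one polynomial in half-space projections, namely a sum
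over the cells of products. In particular, they belong to $\mathcal A$. If $F'$
is a translate of a half-space $F$, then
$P_F-P_{F'}=P_{F\setminus F'}-P_{F'\setminus F}$ is a difference of slab
projections. Changing $\omega_j$ moves only the half-spaces of class $j$, and by
at most $h_j$. Hence
\begin{equation}\label{eq:edge}
 P_\omega-P_{\omega'}\in\II_j
 \quad\text{if $\omega,\omega'$ differ only in coordinate $j$.}
\end{equation}
A normal $n$ of class $i$ is orthogonal to $v_j$ for $j>i$. So the positions of a
half-space with this normal in $P_\omega$ and in $P'_\omega$ differ by
$\sum_{j<i}\omega_jh_j\ip n{v_j}$. This is zero for $i=1$, and is $O(h_{i-1})$
otherwise. Thus $P_\omega-P'_\omega\in\II_0$, and \eqref{eq:gap} gives
\begin{equation}\label{eq:quotient}
 \norm{P_\omega-\Pi}_{\mathcal A/\II_0}\le q.
\end{equation}

We next rotate $P_\omega$ so that it becomes equal to $\Pi$ modulo $\II_0$. For a
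projection $P$, put
\begin{equation*}
 z=\chi(P-\Pi)+\Pi P-P\Pi,\qquad\chi(t)=\max\{1-t^2,1-q^2\}.
\end{equation*}
The real part of $z$ is at least $1-q^2$, so $z$ is invertible. Let
$u=z(z^*z)^{-1/2}$ and $\Psi(P)=uPu^*$. Then $u$ is unitary, so $\Psi(P)$ is a
projection with the same traces as $P$. If $\norm{P-\Pi}\le q$, then $z$ is the
usual intertwining operator $\Pi P+(1-\Pi)(1-P)$. In that case $zP=\Pi z$, so
$z^*z$ commutes with $P$ and $\Psi(P)=\Pi$.

The construction of $\Psi$ commutes with quotient maps. Therefore the projections
$\Psi(P_\omega)$ still satisfy \eqref{eq:edge}, and \eqref{eq:quotient} gives
$\Psi(P_\omega)-\Pi\in\II_0$. Apply Lemma~\ref{lem:cube} with
$R_{(0,\omega)}=\Pi$ and $R_{(1,\omega)}=\Psi(P_\omega)$. The terms containing
$\Pi$ cancel because $k\ge1$. We obtain matrix projections $D,e$ with
\begin{equation*}
 \tau(D_h-e_h)=\Delta(h).
\end{equation*}
By the claim, $D-e=a+b$, where $\norm a\le1/4$ and the entries of $b$ satisfy
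\eqref{eq:negligible}. Lemma~\ref{lem:index}, applied for each $h$, yields
$|\Delta(h)|\le16\,\tau(b_h^*b_h)=o(h_1\cdots h_k)$.
\end{proof}

\section{Geometric constructions}\label{sec:geom}

It remains to find nested limits when $S$ is not a polytope, and to compute
$\Delta(h)$ when it is.

\subsection{Two limits of a convex set}

Given an orthonormal basis $v_1,\ldots,v_d$, define two charts on a small cube by
\begin{align*}
 \gamma_{\rm in}(t)&=t_dv_1+t_{d-1}v_2+\cdots+t_1v_d,\\
 \gamma_{\rm out}(t)&=t_1v_1+t_1t_2v_2+\cdots+t_1\cdots t_dv_d.
\end{align*}
We denote the corresponding limits by $E^{\rm in}$ and $E^{\rm out}$. A finite
sequence is \emph{positive} if it has a nonzero entry and the first such entry is
positive. For an affine function $\ell$ with linear part $\ell'$, put
\begin{equation*}
 [\ell]_y=\bigl(\ell(y),\ell'(v_1),\ldots,\ell'(v_d)\bigr).
\end{equation*}
Let $C$ be the interior of a convex body. Let $\mathcal L(C)$ be the compact
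family of functions $\ell(y)=\sup_{x\in C}\ip nx-\ip ny$ with $|n|=1$. Then $C$
is the set where all of them are strictly positive.

\begin{lemma}\label{lem:convex}
The sets $C^{\rm in}$ and $C^{\rm out}$ exist and have the following properties.
\begin{enumerate}
\item[(i)] $y\in C^{\rm out}$ if and only if $[\ell]_y$ is positive for all
$\ell\in\mathcal L(C)$.
\item[(ii)] $C^{\rm in}\subset C^{\rm out}$.
\item[(iii)] If $y\in C^{\rm in}$, then $\overline C$ contains a $d$-simplex
$\{\ell_0\ge0,\ldots,\ell_d\ge0\}$ with every $[\ell_j]_y$ positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a,b$ be continuous real functions on a compact set. If $(a,b)$ is a positive
pair at every point, then compactness gives $a+tb>0$ everywhere for all small
$t>0$. Otherwise this inequality fails at some fixed point for all small $t>0$.

Put $w_d=v_d$ and $w_j=v_j+t_{j+1}w_{j+1}$, so that
$\gamma_{\rm out}(t)=t_1w_1$. We claim that the first $j$ limits in
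\eqref{eq:limit} give the indicator of the condition that
\begin{equation*}
 \bigl(\ell(y),\ell'(v_1),\ldots,\ell'(v_{j-1}),\ell'(w_j)\bigr)
 \text{ is positive for all }\ell\in\mathcal L(C).
\end{equation*}
For $j=1$, this is the observation above. To pass from $j$ to $j+1$, apply it on
the compact subset of $\mathcal L(C)$ where the first $j$ entries vanish, with
$a=\ell'(v_j)$ and $b=\ell'(w_{j+1})$. The case $j=d$ is (i).

For any convex set $E$, let $L_vE$ be the set of $y$ such that $y+tv\in E$ for
all small $t>0$. It is a convex subset of $\overline E$. A line meets $E$ in an
interval, so $\one_E(y+tv)\to\one_{L_vE}(y)$ as $t\downarrow0$. Hence
$E^{\rm in}=L_{v_1}\cdots L_{v_d}E$ exists. For $E=\{\ell>0\}$, it is the set
where $[\ell]_y$ is positive. Since limits preserve inclusions, (ii) follows
from (i).

If $y\in C^{\rm in}$, we can choose $r_1,\ldots,r_d>0$ in turn so that
\begin{equation*}
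 y+r_1v_1+\cdots+r_jv_j\in L_{v_{j+1}}\cdots L_{v_d}C\subset\overline C
 \qquad(0\le j\le d).
\end{equation*}
In the coordinates $s_j(x)=\ip{x-y}{v_j}/r_j$, these points span the simplex
$1\ge s_1\ge\cdots\ge s_d\ge0$. Its defining functions $1-s_1$, $s_j-s_{j+1}$ and
$s_d$ all give positive sequences at $y$. This proves (iii).
\end{proof}

\subsection{Finite unions}

We prove part (i) of Theorem~\ref{thm:main}. Write
$S=\bigcup_i\overline{C_i}$, where the $C_i$ are interiors of convex bodies. The
open set $\bigcup_iC_i$ has null boundary and differs from $S$ by a null set.
The limits \eqref{eq:limit} commute with finite unions. So
Lemma~\ref{lem:convex}(ii) and Theorem~\ref{thm:nested} give
\begin{equation}\label{eq:equal}
 \bigcup_iC_i^{\rm in}=\bigcup_iC_i^{\rm out}
 \quad\text{for every orthonormal basis.}
\end{equation}

Suppose that $S$ is not a polytope. Since $S$ is the closure of its interior, no
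finite union of $d$-simplices in $S$ has full measure in $S$. Hence there is an
ultrafilter $\UU$ on $\R^d$ that contains $S$, the complement of every
hyperplane, and the complement of every $d$-simplex contained in $S$. As $S$ is
compact, $\UU$ converges to a point $y$.

Let $\Gamma$ be the set of vectors $n$ with $\{x:\ip n{x-y}>0\}\in\UU$. This is a
convex cone which omits $0$ and contains exactly one of $\pm n$ for each $n\ne0$.
By separation, there is a unit vector $v_1$ with $\ip n{v_1}\ge0$ on $\Gamma$.
Then $\Gamma$ contains every $n$ with $\ip n{v_1}>0$. Repeat the argument for
$\Gamma\cap v_1^\perp$, and continue. This gives an orthonormal basis
$v_1,\ldots,v_d$ such that, for every affine function $\ell$,
\begin{equation}\label{eq:ultra}
 \{\ell>0\}\in\UU\quad\Longleftrightarrow\quad[\ell]_y\text{ is positive}.
\end{equation}
The case $\ell(y)\ne0$ follows from the convergence of $\UU$ to $y$.

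Since $S\in\UU$, some $\overline{C_i}$ belongs to $\UU$. No hyperplane belongs to
$\UU$, so $\{\ell>0\}\in\UU$ for all $\ell\in\mathcal L(C_i)$. By
\eqref{eq:ultra} and Lemma~\ref{lem:convex}(i), $y\in C_i^{\rm out}$. By
\eqref{eq:equal}, $y\in C_{i'}^{\rm in}$ for some $i'$. Now
Lemma~\ref{lem:convex}(iii) and \eqref{eq:ultra} give a $d$-simplex in $S$ that
belongs to $\UU$. This contradicts the choice of $\UU$, and proves part (i).

\subsection{Polytopes}

Part (ii) follows from Theorem~\ref{thm:volume} and the next lemma, which holds
for every polytope. We use the notation of Subsection~\ref{subsec:faces}.

\begin{lemma}\label{lem:mixed}
We have $\Delta(h)/(h_1\cdots h_k)\to H_{\mathbf v}(\overline S)$ as
$h\downarrow0$.
\end{lemma}

\begin{proof}
Both sides are sums over the cells, so we consider one cell $C$. Use orthonormal
coordinates with $y_j=\ip y{v_j}$ for $j\le k$. Add to the description of $C$ the
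inequalities $|y_j|\le M$ for $j\le k$, with $M$ large. Add also the inequalities
of a large parallelepiped whose normals have class $k+1$. This is possible
because $k<d$, and it does not change $C(s)$ for small $s$.

The inequalities of class $j\le k$ defining $C(s)$ now read
\begin{equation*}
 \alpha_j+s_j\le y_j\le\beta_j+s_j,
\end{equation*}
where $\alpha_j,\beta_j$ are continuous functions of $(y_1,\ldots,y_{j-1})$. For
$0\le j\le k$ and $a\in\R^j$, let $C^j(a)$ be the subset of the flat
$\{(y_1,\ldots,y_j)=a\}$ defined by the inequalities of class greater than $j$,
with $s=0$. Thus $C^0=C$. The affine functions in these inequalities are
nonconstant on that flat. In particular, dominated convergence shows that
$g(a)=\vol_{d-k}C^k(a)$ belongs to $C_c(\R^k)$.

For $\varphi\in C_c(\R^j)$ and $a\in\R^{j-1}$ with $\alpha_j(a)\le\beta_j(a)$, put
\begin{align*}
 \mathcal D_j\varphi(a)&=\varphi(a,\beta_j(a))-\varphi(a,\alpha_j(a)),\\
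 \mathcal D_j^h\varphi(a)&=\frac1{h_j}\int_0^{h_j}
 \bigl(\varphi(a,\beta_j(a)+r)-\varphi(a,\alpha_j(a)+r)\bigr)\dd r.
\end{align*}
Set both equal to zero when $\alpha_j(a)>\beta_j(a)$. These operators map
$C_c(\R^j)$ to $C_c(\R^{j-1})$ with norm at most $2$, and
$\mathcal D_j^h\varphi\to\mathcal D_j\varphi$ uniformly. The volume of $C(s)$ is
the iterated integral of $g$ over the ranges
$\alpha_j+s_j\le y_j\le\beta_j+s_j$. Each $s_j$ enters only one of the
integrations. The mixed difference divided by $h_1\cdots h_k$ is therefore
\begin{equation*}
 \mathcal D_1^h\cdots\mathcal D_k^hg\longrightarrow
 \mathcal D_1\cdots\mathcal D_kg.
\end{equation*}

To identify the limit, put $H^k=\vol_{d-k}$ and
\begin{equation*}
 H^{j-1}(F)=H^j(F_{v_j})-H^j(F_{-v_j}),
\end{equation*}
so that $H^0=H_{\mathbf v}$. Here $H^j$ is defined on convex polytopes on which
$y_1,\ldots,y_j$ are constant, and $H^j(\emptyset)=0$. Downward induction shows
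that
\begin{equation}\label{eq:simple}
 H^j(F)=0\qquad\text{if }\dim F<d-j.
\end{equation}
Indeed, the two faces $F_{\pm v_{j+1}}$ either both equal $F$ or both have
smaller dimension than $F$.

Let $g_j(a)=H^j(C^j(a))$. Then $g_k=g$ and $g_0=H_{\mathbf v}(C)$, so it suffices
to prove $g_{j-1}=\mathcal D_jg_j$. Fix $a\in\R^{j-1}$. The polytope
$F=C^{j-1}(a)$ is the union of the $C^j(a,t)$ with
$\alpha_j(a)\le t\le\beta_j(a)$. If $F$ is empty, both sides vanish at $a$.
Otherwise we claim that
\begin{equation*}
 H^j(F_{v_j})=g_j(a,\beta_j(a)).
\end{equation*}
If $C^j(a,\beta_j(a))$ is nonempty, it equals $F_{v_j}$. If it is empty, then
$F_{v_j}=C^j(a,t)$ for some $t<\beta_j(a)$. This face has dimension less than
$d-j$. Otherwise a point of its relative interior would satisfy all inequalities
of class greater than $j$ strictly, and could be moved inside $F$ in the
direction $v_j$. By \eqref{eq:simple}, both sides of the claim then vanish. In
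the same way $H^j(F_{-v_j})=g_j(a,\alpha_j(a))$. Subtracting gives
$g_{j-1}=\mathcal D_jg_j$.
\end{proof}

Theorem~\ref{thm:main} is now proved.

\subsection{Convex bodies and rational polytopes}

The remaining steps are known facts about Hadwiger invariants (see
\cite{GRS12,LL19,LL21}). We include the short arguments.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) By Theorem~\ref{thm:main}, the body is a convex polytope $C$ with vanishing
invariants. The case $k=1$ says that $\vol_{d-1}C_v=\vol_{d-1}C_{-v}$ for all
$v$. Minkowski's theorem states that a convex polytope is determined up to
translation by its facet normals and facet volumes \cite{Sch14}. So $C$ is a
translate of $-C$, and we may assume $C=-C$. If $d\ge3$ and $F=C_{v_1}$ is a
facet, this symmetry gives
\begin{equation*}
 0=H_{(v_1,v_2)}(C)=2\bigl(\vol_{d-2}F_{v_2}-\vol_{d-2}F_{-v_2}\bigr)
\end{equation*}
for every unit vector $v_2\perp v_1$. By Minkowski's theorem, $F$ is centrally
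symmetric. For $d=2$, the facets are segments.

(ii) For $d\le3$, part (i) says that all faces are centrally symmetric. The
converse is the theorem of Debernardi and Lev \cite{DL22}.

(iii) In view of Theorem~\ref{thm:main} and \cite{GL14,K15}, we need only show
that a rational polytope $S$ with vanishing invariants is a lattice multi-tile.
Dissect $S$ into simplices with vertices in $N^{-1}\Z^d$, and let
$0\ne\xi\in N\Z^d$. For a face $F$ of one of the simplices, let $\xi_F$ be the
component of $\xi$ parallel to $F$. If $\xi_F=0$, then $e_\xi=1$ on $F$.
Otherwise the divergence theorem gives
\begin{equation*}
 \int_Fe_\xi=\sum_v\frac{\ip\xi v}{2\pi i|\xi_F|^2}\int_{F_v}e_\xi,
\end{equation*}
where $v$ runs over the outer unit normals of the facets of $F$, taken parallel
to $F$.

Iterating, we write $\int_Se_\xi$ as a sum over chains of faces whose dimensions
drop by one at each step. A chain with normals $v_1,\ldots,v_k$ contributes the
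volume of its last face times a coefficient. This coefficient depends only on
$\xi,v_1,\ldots,v_k$, and is odd in each $v_j$. By \eqref{eq:simple}, the sum
\eqref{eq:hadwiger} may be restricted to chains of this kind. Thus
$\int_Se_\xi$ is a linear combination of the numbers $H_{\mathbf v}(S)$ and of
the analogous sums with $k=d$. The latter vanish, because the two endpoints of an
edge cancel. So all nonconstant Fourier coefficients of the
$N^{-1}\Z^d$-periodization of $\one_S$ are zero, and $S$ is a lattice multi-tile.
\end{proof}

\section{Sets with holes}\label{sec:holes}

A set with a round hole is not a finite union of convex bodies. Part (i) of
Theorem~\ref{thm:main} can fail for such sets.

\begin{example}
Let $D\subset\R^2$ be the unit disk centred at the origin, and let
\begin{equation*}
 S=\bigl([-1,1]^2+D\bigr)\setminus D.
\end{equation*}
Then $L^2(S)$ has a Riesz basis of exponentials.
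\end{example}

\begin{proof}
The rounded square consists of twelve unit lattice squares and of translates of
the four quarters of $D$ by vectors in $\Z^2$. Hence the $\Z^2$-translates of $S$
cover almost every point twelve times, and \cite{GL14} applies.
\end{proof}

In this example the hole has the same radius as the outer arcs. When the radii
differ, Theorem~\ref{thm:nested} can still be used, with charts that detect one
value of the curvature.

\begin{proposition}\label{prop:shells}
Let $d\ge2$, and let $S$ be a finite union of sets
\begin{equation*}
 S_j=\{y\in\R^d:a_j<|y-c_j|<b_j\},\qquad0\le a_j<b_j,
\end{equation*}
which may overlap. Suppose that $b_1\ne a_j$ for all $j$, and that the sphere
$|y-c_1|=b_1$ contains a point $y_0$ outside $\bigcup_{j\ne1}\overline{S_j}$.
Then $L^2(S\times K)$ has no Riesz basis of exponentials.
\end{proposition}

\begin{proof}
When $a_j=0$, we replace $S_j$ by the full open ball. Put $R=b_1$, and choose an
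orthonormal basis with $v_d=(c_1-y_0)/R$. Define charts on a small cube by
\begin{equation*}
 \gamma_\pm(t)=t_1w+\frac{(1\pm t_d)t_1^2|w|^2}{2R}\,v_d,
 \qquad w=v_1+\sum_{j=2}^{d-1}t_jv_j.
\end{equation*}
For a ball $B(c,r)$ and a point $y$, the polynomial
$r^2-|y+\gamma_\pm(t)-c|^2$ equals
\begin{equation*}
 r^2-|y-c|^2+2t_1\ip{c-y}w
 +t_1^2|w|^2\Bigl(\frac{(1\pm t_d)\ip{c-y}{v_d}}R-1\Bigr)+O(t_1^4).
\end{equation*}
All successive limits of the sign of a polynomial exist. The last one is the sign
of the coefficient of its lexicographically lowest monomial. Here that sign is
the same for both charts unless the first two terms vanish identically, which
means that $c-y$ is $rv_d$ or $-rv_d$. The third term then shows that the signs
differ only if $r=R$ and $c-y=Rv_d$. In that case the sign is positive for
$\gamma_+$ and negative for $\gamma_-$.

No hole has radius $R$, so $S^{\gamma_-}\subset S^{\gamma_+}$. The point $y_0$
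belongs to the second set and not to the first. By Theorem~\ref{thm:nested},
there is no Riesz basis.
\end{proof}

If the closures of the $S_j$ are disjoint, the hypotheses hold once we choose
$b_1$ to be the largest outer radius. This recovers parts (iii) and (v) of
\cite[Theorem~1.1]{W26}.

\end{document}
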